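\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,mathtools}
\usepackage{enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{question}[thm]{Question}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\inv}{\operatorname{inv}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fe}{\mathfrak e}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fs}{\mathfrak s}
\newcommand{\fu}{\mathfrak u}
\newcommand{\eps}{\varepsilon}

\title[The lifting problem in bounded dimension]{The lifting problem for Galois representations of global fields in bounded dimension}
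\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Every mod $p$ Galois representation of a global field of dimension at most $4$ lifts modulo $p^2$. This fails in dimension $5$, already over $\Q$. For every odd prime $p$ and every global field $F$ of characteristic not $p$ with $\mu_{p^2}\not\subset F(\mu_p)$, we construct a representation of dimension at most $8$ that does not lift; Scavia's examples have dimension $2p[F(\mu_p):F]$. The hypothesis on $F$ is necessary for a uniform bound: if $\mu_{p^2}\subset F(\mu_p)$ and $p$ is large in terms of $n$, then every $n$-dimensional representation lifts.
\end{abstract}

\maketitle

\section{Introduction}

Let $F$ be a field with absolute Galois group $G_F$, and let $k$ be a finite field of characteristic $p$. A continuous homomorphism $G_F\to\GL_n(k)$ \emph{lifts} if it is the reduction of a continuous homomorphism $G_F\to\GL_n(W_2(k))$. We write $\nu(F,k)$ for the least $n$ such that some $n$-dimensional representation does not lift, and we set $\nu(F,k)=\infty$ if there is no such $n$. Adding trivial summands gives non-liftable representations in every dimension $n\geq\nu(F,k)$.

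An argument of Khare and Serre \cite{Kha97} gives $\nu(F,k)\geq3$ for every field $F$. Merkurjev and Scavia \cite{MS24,MS25} showed that for odd $p$ the value $3$ is attained by suitable fields. On the other hand, $\nu(F,k)=\infty$ if $F$ has characteristic $p$, and also if $F$ is a local field, by B\"ockle \cite{Boc03}.

Now let $F$ be a global field of characteristic not $p$. Khare and Larsen \cite{KL20} proved that $\nu(F,\F_p)\geq4$ if $p$ is odd and $\mu_{p^2}\subset F$. Scavia \cite[Theorems~1.2 and~1.3]{Sca26} proved that $\nu(F,k)=\infty$ if $p=2$, and that
\[
\nu(F,\F_p)\leq 2p\,[F(\mu_p):F]\qquad\text{if $p$ is odd and $\mu_{p^2}\not\subset F(\mu_p)$.}
\]
Over $\Q$ this bound is $2p(p-1)$. Luo has studied two variants of the problem. He showed that a lift to characteristic zero always exists if the coefficient ring may be ramified \cite{Luo26a}, and that lifting modulo $p^2$ can fail in dimension $2$ if no new ramified places are allowed \cite{Luo26b}. We consider the following question.

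\begin{question}
How large is $\nu(F,k)$ for a global field $F$? Is it bounded independently of the odd prime $p$?
\end{question}

Our first theorem replaces the dimension in Scavia's theorem by an absolute constant.

\begin{thm}\label{thm:eight}
Let $p$ be an odd prime, and let $F$ be a global field of characteristic not $p$ with $\mu_{p^2}\not\subset F(\mu_p)$. Set $n=6$ if $p=3$, and $n=\min(p,8)$ if $p\geq5$. There is a continuous homomorphism $\rho\colon G_F\to\GL_n(\F_p)$ which does not lift to $\GL_n(\Z/p^2\Z)$, although $\rho_v$ lifts to $\GL_n(\Z_p)$ for every place $v$.
\end{thm}

The second gives a lower bound with no hypothesis on $F$, $p$ or $k$.

\begin{thm}\label{thm:four}
Let $F$ be a global field, let $k$ be a finite field, and let $n\leq4$. Every continuous homomorphism $G_F\to\GL_n(k)$ lifts to $\GL_n(W_2(k))$.
\end{thm}

The third shows that Theorem~\ref{thm:eight} is false without the hypothesis on roots of unity, whatever constant is put in place of $8$.

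\begin{thm}\label{thm:large}
For every $n\geq1$ there is an integer $p_0(n)$ with the following property. Let $k$ be a finite field of characteristic $p>p_0(n)$, and let $F$ be a global field of characteristic not $p$ with $\mu_{p^2}\subset F(\mu_p)$. Then every continuous homomorphism $G_F\to\GL_n(k)$ lifts to $\GL_n(W_2(k))$.
\end{thm}

Together they give two sharp statements.

\begin{cor}
\begin{enumerate}[label=\textup{(\arabic*)}]
\item The minimum of $\nu(F,k)$ over all global fields $F$ and all finite fields $k$ is $5$. It is attained by $(\Q,\F_5)$.
\item Let $n\geq8$, let $k$ be a finite field of odd characteristic $p>p_0(n)$, and let $F$ be a global field of characteristic not $p$. All $n$-dimensional representations of $G_F$ over $k$ lift if and only if $\mu_{p^2}\subset F(\mu_p)$.
\end{enumerate}
\end{cor}

In particular, $5\leq\nu(\Q,\F_p)\leq8$ for every odd prime $p$. We do not determine the exact value for $p\neq5$, and we do not make $p_0(n)$ explicit.

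\subsection{Proof outlines}
By Poitou--Tate duality, $\rho$ lifts if and only if its obstruction class is orthogonal to every class $\xi\in H^1(F,\ad(\rho)(1))$ that is trivial at all places. Write $\xi_v$ as the coboundary of a matrix $P_v$. In the situations we consider, and when $\mu_p\subset F$, the pairing has the form
\[
\sum_v\inv_v\beta(f_v),
\]
where $\beta$ is the Bockstein map and $f_v$ is a character of $G_{F_v}$. In the simplest case $f_v=\tr(P_v\log\rho_v)$.

For Theorem~\ref{thm:eight}, we find a pencil of nilpotent matrices $x+sz$ along which this trace takes one value for $s\neq0$ and another at $s=0$. We then modify a liftable representation built from $x$ so that exactly two terms of the sum change. The idea of playing such a jump against Brauer reciprocity is due to Scavia \cite[\S6]{Sca26}, who uses a commuting pair of matrices of size $2p$. For $p=3$ we use his module, with an added grading that avoids induction from $F(\mu_3)$. For $p\geq5$ our matrices do not commute.

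For Theorem~\ref{thm:four}, we show that the first-order deformation defined by $\xi$ preserves a flag, and that the $f_v$ are the restrictions of one global character. There is one exceptional configuration, with $p=3$, where a second reciprocity relation makes the sum vanish.

For Theorem~\ref{thm:large}, we replace the flag by a central extension of a nilpotent Lie algebra. For large $p$ this extension lifts to $W_2(k)$ compatibly with all the $P_v$. The Bocksteins vanish when $\mu_{p^2}\subset F$.

\subsection*{Notation}
All homomorphisms and cochains on profinite groups are continuous, and $\delta$ is the coboundary. A subscript $v$ denotes restriction to $G_{F_v}$. We fix a generator of $\Z_p(1)$ and write $\chi$ for the cyclotomic character, so that $M(1)$ is $M$ with the action multiplied by $\chi$. The matrix unit $E_{ij}$ sends the basis vector $e_j$ to $e_i$. We write $[x,y]=\ad(x)(y)=xy-yx$ and $(g,g')=gg'g^{-1}g'^{-1}$. If $X^p=0$, we set $\exp X=\sum_{j<p}X^j/j!$.

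From now on $p$ is odd and $F$ is a global field of characteristic not $p$. The remaining cases of Theorem~\ref{thm:four} follow from \cite[Theorem~1.2]{Sca26} for $p=2$, and from $\operatorname{cd}_p(G_F)\leq1$ if $F$ has characteristic $p$.

\section{Preliminaries on the lifting problem}

\subsection{The lifting obstruction}
We identify $k$ with $pW_2(k)$ through multiplication by $p$. Let $\rho\colon G_F\to\GL_n(k)$ be a homomorphism, and let $\ad(\rho)$ be $M_n(k)$ with the conjugation action. If $\widetilde\rho$ is a set-theoretic lift of $\rho$ to $\GL_n(W_2(k))$, the equation
\[
\widetilde\rho(\sigma)\widetilde\rho(\tau)=(1+p\,\omega(\sigma,\tau))\widetilde\rho(\sigma\tau)
\]
defines a cocycle $\omega$. Its class $o(\rho)\in H^2(F,\ad(\rho))$ vanishes exactly when $\rho$ lifts. This vanishing is unaffected by adding a trivial summand to $\rho$, by enlarging $k$, or by restricting to an open subgroup of index prime to $p$.

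For a character $a$ with values in the additive group $k$, the Bockstein $\beta(a)$ is the class of $(\delta\widetilde a)/p$, where $\widetilde a$ is a set-theoretic lift of $a$ to $W_2(k)$. By Kummer theory, $\beta=0$ over a field containing $\mu_{p^2}$.

\subsection{Poitou--Tate duality}
We extend the local invariants linearly to maps $\inv_v\colon H^2(F_v,k(1))\to k$. The invariants of a global class add up to zero (Brauer reciprocity), and a global class that vanishes at all places is zero \cite[Theorem~8.1.17]{NSW08}. Call a cocycle $\xi\in Z^1(F,\ad(\rho)(1))$ \emph{locally trivial} if for every $v$ there is $P_v\in M_n(k)$ with $\xi_v=\delta P_v$.

\begin{prop}\label{prop:pt}
Let $\omega$ represent $o(\rho)$, and let $\xi$ be locally trivial. There is a cochain $h\in C^2(F,k(1))$ with $\delta h=\tr(\xi\cup\omega)$, and
\begin{equation}\label{eq:pairing}
\langle\xi,\rho\rangle\coloneqq\sum_v\inv_v[\tr(P_v\omega_v)-h_v]\in k
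\end{equation}
depends only on $\rho$ and on the class of $\xi$. Moreover, $\rho$ lifts if and only if $\langle\xi,\rho\rangle=0$ for every locally trivial $\xi$.
\end{prop}

\begin{proof}
Every $\rho_v$ lifts \cite[Theorem~1.1]{Boc03}, so $o(\rho)$ vanishes at all places. The form $\operatorname{Tr}_{k/\F_p}\tr(XY)$ identifies the Tate dual of $\ad(\rho)$ with $\ad(\rho)(1)$. The Poitou--Tate pairing between the everywhere locally trivial classes in $H^1(F,\ad(\rho)(1))$ and in $H^2(F,\ad(\rho))$ is perfect \cite[Chapter~I, Theorem~4.10]{Mil06}. By its description in terms of cochains \cite[Chapter~I, \S4]{Mil06} (see also \cite[\S5.1]{Sca26}), its value on $(\xi,o(\rho))$ is the trace to $\F_p$ of \eqref{eq:pairing}. Since \eqref{eq:pairing} is $k$-linear in $\xi$, the assertions follow.
\end{proof}

Fix a partition of $n$ into consecutive blocks. Let $\fp$ be the algebra of block upper triangular matrices, and let $\fu\subset\fp$ be the ideal of matrices with zero diagonal blocks. If $\xi$ takes values in $\fp$ and $\omega$ takes values in $\fu$, we may take $h=0$, so that
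\begin{equation}\label{eq:flag}
\langle\xi,\rho\rangle=\sum_v\lambda_v(\rho),\qquad\lambda_v(\rho)\coloneqq\inv_v[\tr(P_v\omega_v)].
\end{equation}
The map $\fu\to k(1)$, $u\mapsto\tr(P_vu)$, is $G_{F_v}$-equivariant. Hence $\lambda_v(\rho)$ depends on $\omega_v$ only through its class in $H^2(F_v,\fu)$. It does not depend on the choice of $P_v$, because $o(\rho_v)=0$.

\subsection{First-order deformations}\label{subsec:def}
In proving Theorems~\ref{thm:four} and~\ref{thm:large} we may replace $F$ by an extension of degree prime to $p$. For those proofs we therefore assume that $\mu_p\subset F$ and that $\rho(G_F)$ is a nontrivial $p$-group.

Let $k[\eps]$ be the dual numbers, and write $x=\bar x+\eps\dot x$ for $x\in M_n(k[\eps])$. Call $x$ \emph{constant} if $\dot x=[\bar x,P]$ for some $P\in M_n(k)$. Equivalently, $x$ is conjugate under $\GL_n(k[\eps])$ to a matrix over $k$. For a locally trivial $\xi$, set
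\[
\rho_\xi\coloneqq(1+\eps\xi)\rho,\qquad G\coloneqq\rho_\xi(G_F),\qquad G_v\coloneqq\rho_\xi(G_{F_v}).
\]
Then $\dot g=[\bar g,P_v]$ for all $g\in G_v$. By Chebotarev's theorem, every element of $G$ is constant. In particular:
\begin{equation}\label{eq:constant}
\text{if $g\in G$ and $(\bar g-1)^j=0$, then $(g-1)^j=0$.}
\end{equation}
The case $j=1$ says that $g\mapsto\bar g$ is injective on $G$.

\section{Proof of Theorem~\ref{thm:eight}}

\subsection{Pencils with a jump}
Consider matrices $x,z,D\in M_n(\Z)$ and $P_s\in M_n(\F_p)$ for $s\in\F_p$. Let $\fa\subset M_n(\F_p)$ be the span of the matrices $\ad(x)^j(z)$, $j\geq0$. Set $X_s\coloneqq x+sz$ and $g_s\coloneqq\exp X_s$ in $M_n(\F_p)$. We call these data a \emph{pencil with a jump} if the following conditions hold.
\begin{enumerate}[label=(P\arabic*)]
\item The matrices $x$ and $z$ are strictly upper triangular, and every product of $p$ factors from $\{x,z\}$ is zero. Either $\fa\cdot\fa=0$ or $\fa=\F_pz$.
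\item The matrix $D$ is diagonal and $[D,x]=x$. For $c\in\F_p^\times$ we have $c^Dzc^{-D}=z$ and $c^DP_0c^{-D}=c^{-1}P_0$.
\item The matrix $\Xi\coloneqq g_sP_sg_s^{-1}-P_s$ is independent of $s$, is upper triangular, and commutes with $\fa$.
\item $\tr(P_1X_1)=\tr(P_{-1}X_{-1})\neq\tr(P_0X_0)$.
\end{enumerate}
By (P1), the Baker--Campbell--Hausdorff formula applies to $\F_px+\fa$, in which $\fa$ is an abelian ideal. For $c,s\in\F_p$ it gives
\begin{equation}\label{eq:theta}
g_s^c=\exp(s\theta(c))\,g_0^c,\qquad\theta(c)\coloneqq\sum_{j=0}^{p-2}\frac{c^{j+1}}{(j+1)!}\ad(x)^j(z)\in\fa.
\end{equation}
Thus $\theta\in Z^1(\F_p,\fa)$, where $1\in\F_p$ acts through conjugation by $g_0$.

\begin{lemma}\label{lem:pencil}
A pencil with a jump exists for $n=8$ if $p\geq7$, for $n=p$ if $p\geq5$, and for $n=6$ if $p=3$.
\end{lemma}

\begin{proof}
Suppose that $X^p=0$, that $[X,P]=\psi$, and that $X^i\psi X^j=0$ whenever $i+j\geq p-1$. Then the Leibniz rule gives the usual formula
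\begin{equation}\label{eq:conj}
\exp(X)P\exp(-X)-P=\sum_{j=0}^{p-2}\frac{\ad(X)^j(\psi)}{(j+1)!}.
\end{equation}
In each example, $\psi\coloneqq[x,P_0]$ will be upper triangular and will commute with $\fa$. The same then holds for every $\ad(x)^j(\psi)$, and so $\ad(X_s)^j(\psi)=\ad(x)^j(\psi)$.

\emph{The case $n=8$.} Take
\begin{gather*}
x=E_{12}+E_{23}+E_{34}+E_{26}+E_{56}+E_{67}+E_{78},\qquad z=E_{36},\\
D=\diag(4,3,2,1,3,2,1,0).
\end{gather*}
Let every $P_s$ kill $e_6,e_7,e_8$, and define it on the other basis vectors by
\[
\begin{array}{c|c|c}
 & s=0 & s\neq0\\ \hline
e_1 & e_5 & 0\\
e_2 & e_6-e_3 & s^{-1}e_5\\
e_3 & e_7-e_4 & s^{-1}(e_6-e_3)-e_4\\
e_4 & e_8 & s^{-1}(e_7-e_4)\\
e_5 & e_3-e_6 & e_3+se_4-s^{-1}e_5-e_6.
\end{array}
\]
Evaluating on the basis, we find $[X_s,P_s]=\psi=E_{44}-E_{55}$ for every $s$, and
\[
\tr(P_0X_0)=-2,\qquad\tr(P_sX_s)=-1\quad(s\neq0).
\]
The space $\fa$ lies in the span of the $E_{ij}$ with $i\leq3$ and $j\geq6$. Hence $\fa\cdot\fa=0$, and $\psi$ commutes with $\fa$. Give $e_1,\dots,e_8$ the levels $5,4,3,2,3,2,1,0$. Both $x$ and $z$ raise the level, and $\psi$ preserves it. This proves (P1) and shows that \eqref{eq:conj} applies to every $X_s$, which gives (P3). Finally, $z$ and $P_0$ have weights $0$ and $-1$ for $D$, which gives (P2).

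\emph{The case $n=p$.} Take
\begin{gather*}
x=E_{12}+E_{13}+\sum_{i=3}^{p-1}E_{i,i+1},\qquad z=E_{23},\\
D=\diag(p-2,p-3,p-3,p-4,\dots,0),\\
P_0=2E_{31}-E_{21}+2E_{42}+\sum_{i=3}^{p-1}iE_{i+1,i}.
\end{gather*}
Here $\fa$ lies in the span of the $E_{ij}$ with $i\leq2$ and $j\geq3$. We have $\psi=1+E_{23}$ and $\tr(P_0X_0)=-2$.

\emph{The case $n=6$, $p=3$.} Let $J=\sum_{i=1}^5E_{i,i+1}$, and take
\[
x=J^3,\quad z=J^2,\quad D=\diag(1,2,1,0,1,0),\quad P_0=E_{41}-E_{52}+E_{63}.
\]
Here $\fa=\F_3z$, $\psi=\diag(1,-1,1,-1,1,-1)$ and $\tr(P_0X_0)=1$.

In the last two cases, (P1) and (P2) hold by inspection, and \eqref{eq:conj} applies to $x$. So $\Xi\coloneqq g_0P_0g_0^{-1}-P_0$ is upper triangular, has the same diagonal as $\psi$, and commutes with $\fa$. It remains to construct $P_s$ for $s\neq0$.

Consider the vectors $X_s^je$ with $0\leq j<p$, where $e=e_p$ if $n=p$, and $e\in\{e_5,e_6\}$ if $n=6$. They form a basis adapted to the standard flag. Hence $\F_p^n$ and $M_n(\F_p)$ are free modules over $\F_p[\langle g_s\rangle]$. By \eqref{eq:theta}, $g_s$ and $g_0$ act in the same way on the centralizer of $\fa$, so
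\[
\sum_{j<p}g_s^j\Xi g_s^{-j}=\sum_{j<p}g_0^j\Xi g_0^{-j}=0.
\]
By freeness there is $P_s$ with $g_sP_sg_s^{-1}-P_s=\Xi$, which proves (P3).

We have $[g_s,P_s]=\Xi g_s$, and $X_s$ is a polynomial in $g_s-1$ with linear term $g_s-1$. By the Leibniz rule, $[X_s,P_s]$ is upper triangular with the same diagonal as $\psi$. Let $D_s$ multiply $X_s^je$ by $j$. Then $[D_s,X_s]=X_s$, and $D_s$ is upper triangular with diagonal $(p-1,\dots,1,0)$ or $(2,2,1,1,0,0)$. Therefore
\[
\tr(P_sX_s)=\tr(P_s[D_s,X_s])=\tr(D_s[X_s,P_s])=\tr(D_s\psi)=0,
\]
which proves (P4).
\end{proof}

\subsection{Construction of the representation}
Fix a pencil with a jump, and assume that $\mu_{p^2}\not\subset F(\mu_p)$. By Chebotarev's theorem there are two finite places $v_1,v_2$ whose residue fields have order congruent to $1$ modulo $p$ but not modulo $p^2$. By local class field theory, a ramified character $G_{F_{v_i}}\to\F_p$ does not lift to $\Z/p^2\Z$. So by weak approximation there is $t\in F^\times$ whose Kummer cocycle $\widetilde\kappa\in Z^1(F,\Z_p(1))$ has a reduction $\kappa$ modulo $p$ satisfying
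\begin{equation}\label{eq:t}
\inv_{v_1}\beta(\kappa_{v_1})=\inv_{v_2}\beta(\kappa_{v_2})=1.
\end{equation}

Since $[D,x]=x$, the map $\sigma\mapsto\exp(\widetilde\kappa(\sigma)x)\chi(\sigma)^D$ is a homomorphism $G_F\to\GL_n(\Z_p)$. Let $\rho_0$ be its reduction modulo $p$. It factors through $\Gal(L/F)$, where $L=F(\mu_p,t^{1/p})$, and $\fa$ is a submodule of $\ad(\rho_0)$. Let $S$ be a finite set containing $v_1,v_2$, the archimedean places, the places above $p$, and the places ramified in $L$. We write $G_{F,S}$ for the Galois group of the maximal extension unramified outside $S$. The next lemma is an instance of the standard method of allowing ramification at completely split places.

\begin{lemma}\label{lem:eta}
There are a finite set $T$ of places outside $S$, all split completely in $L$, and a cocycle $\eta\in Z^1(G_{F,S\cup T},\fa)$ such that
\[
[\eta_{v_1}]=[\theta\circ\kappa_{v_1}],\qquad[\eta_{v_2}]=-[\theta\circ\kappa_{v_2}],\qquad[\eta_v]=0\quad(v\in S\setminus\{v_1,v_2\}).
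\]
\end{lemma}

\begin{proof}
Let $M=\fa^\vee(1)$. The group $H^1(G_{F,S},M)$ is finite. By Chebotarev's theorem we may choose $T$ so that every class in this group which vanishes at all places of $T$ vanishes on $G_L$.

By the Poitou--Tate sequence \cite[Chapter~I, Theorem~4.10]{Mil06}, the images of $H^1(G_{F,S\cup T},\fa)$ and $H^1(G_{F,S\cup T},M)$ in the products of the local cohomology groups over $S\cup T$ are exact annihilators. So it suffices to show that the prescribed classes on $S$ are orthogonal to every $y\in H^1(G_{F,S\cup T},M)$ that vanishes at the places of $T$.

Such a class $y$ is inflated from $\Gal(L/F)$. Let $y_0$ be its restriction to $\Gal(L/F(\mu_p))$, which we identify with $\F_p$ through $\kappa$. Then $y_0\cup\theta=c\,\beta(\mathrm{id})$ in $H^2(\F_p,\F_p)$ for some $c\in\F_p$. The sum of the local pairings is $c\inv_{v_1}\beta(\kappa_{v_1})-c\inv_{v_2}\beta(\kappa_{v_2})$, which is zero by \eqref{eq:t}.
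\end{proof}

\subsection{Proof of Theorem~\ref{thm:eight}}
\begin{proof}[Proof of Theorem~\ref{thm:eight}]
Take a pencil of size $n$ from Lemma~\ref{lem:pencil}, and set $\rho\coloneqq\exp(\eta)\rho_0$. This is an upper triangular representation. Let $\xi$ be the coboundary of $P_0$ in $\ad(\rho_0)(1)$. By (P2),
\[
\xi(\sigma)=g_0^{\kappa(\sigma)}P_0g_0^{-\kappa(\sigma)}-P_0=\sum_{0\leq j<\kappa(\sigma)}g_0^j\Xi g_0^{-j},
\]
where we represent $\kappa(\sigma)$ by an integer in $[0,p)$. The values of $\xi$ are upper triangular and commute with $\fa$. Hence $\xi$ is also a cocycle in $\ad(\rho)(1)$.

For both $\rho$ and $\rho_0$, we compute the obstruction from upper triangular set-theoretic lifts with Teichm\"uller diagonal entries. The resulting cocycles are strictly upper triangular. At each place $v$ we now check that $\rho_v$ lifts to $\Z_p$ and that $\xi_v$ is a coboundary for $\rho_v$, and we compare the terms $\lambda_v(\rho)$ and $\lambda_v(\rho_0)$ of \eqref{eq:flag}. We may change $\eta_v$ by a coboundary: this conjugates $\rho_v$ by an element of $\exp\fa$, which fixes $\xi$ and the flag.

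\emph{Places $v\in S\setminus\{v_1,v_2\}$.} We may assume that $\rho_v=\rho_{0,v}$, so there is nothing to check, and $\lambda_v(\rho)=\lambda_v(\rho_0)$.

\emph{The places $v_1,v_2$.} By \eqref{eq:theta}, we may assume that $\rho_v=\exp(\kappa_vX_s)$ with $s=\pm1$. By (P3), $\xi_v=\delta P_s$. Lift $\rho_v$ set-theoretically using the integer matrix $x\pm z$ and integer representatives of $\kappa_v$. The resulting cocycle is $X_s$ times a cocycle representing $\beta(\kappa_v)$. The same computation applies to $\rho_0$ with $s=0$. By \eqref{eq:t},
\[
\lambda_v(\rho)=\tr(P_{\pm1}X_{\pm1}),\qquad\lambda_v(\rho_0)=\tr(P_0X_0).
\]
To lift $\rho_v$ to $\Z_p$, put $X_s$ in Jordan form and use the formula that defined the lift of $\rho_0$, with a suitable diagonal matrix in place of $D$.

\emph{Places $v\in T$.} Here $\xi_v=0$, so we may take $P_v=0$, and both terms vanish. Also $\rho_v=\exp(\eta_v)$ and $\mu_p\subset F_v$. If $\fa=\F_pz$, then $\rho_v$ lifts to $\Z_p$ as in the previous case. If $\fa\cdot\fa=0$, then $\rho_v$ is an extension of one trivial representation by another. As in \cite{Kha97}, Kummer theory lifts it to an extension of a sum of copies of $\Z_p$ by a sum of copies of $\Z_p(1)$.

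\emph{Places $v\notin S\cup T$.} Here $\rho_v$ is unramified, so it lifts to $\Z_p$. The image of $G_{F_v}$ in $\fa\rtimes\Gal(L/F)$ is cyclic, and it suffices to show that $\xi$ is a coboundary on its Sylow $p$-subgroup. If this subgroup lies in $\fa$, then $\xi$ vanishes on it. Otherwise it has a generator $\sigma$ with $\xi(\sigma)=\Xi$ and $\rho(\sigma)=\exp(u)g_0$, where $u\in\fa$. Conjugation by $\exp\fa$ changes $u$ by an arbitrary element of $[x,\fa]$, and $\fa=\F_p\theta(1)+[x,\fa]$. So we may assume that $\rho(\sigma)=g_s$ for some $s$, and (P3) applies. Both local terms vanish, because they are invariants of unramified classes.

Thus $\xi$ is locally trivial for $\rho$. Since $\rho_0$ lifts, $\sum_v\lambda_v(\rho_0)=0$. By (P4),
\[
\langle\xi,\rho\rangle=\sum_v(\lambda_v(\rho)-\lambda_v(\rho_0))=2\bigl(\tr(P_1X_1)-\tr(P_0X_0)\bigr)\neq0.
\]
By Proposition~\ref{prop:pt}, $\rho$ does not lift.
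\end{proof}

\section{Proof of Theorem~\ref{thm:four}}

We may assume that $n=4$. We fix a locally trivial $\xi$ and use the assumptions and notation of \S\ref{subsec:def}. We must show that $\langle\xi,\rho\rangle=0$.

\subsection{An invariant flag}
\begin{lemma}
The module $V=k[\eps]^4$ has a filtration by $G$-stable free direct summands such that $G$ acts trivially modulo $\eps$ on each graded piece.
\end{lemma}

\begin{proof}
Let $1+c\neq1$ be central in the $p$-group $G$. Since $c$ is constant, the kernels and images of its powers are $G$-stable free direct summands. If $c$ has Jordan type $(4)$ or $(3,1)$, they include a complete flag, and we are done. If $c$ has type $(2,2)$, let $U=\operatorname{im}c\simeq V/\operatorname{im}c$. If $c$ has type $(2,1,1)$, let $U=\ker c/\operatorname{im}c$; here $\operatorname{im}c$ and $V/\ker c$ have rank one. It suffices to find a filtration of the rank two module $U$.

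For $g\in G$, the operator $(g-1)^2$ has trace zero on $V$ and vanishes on subquotients of rank one. So it has trace zero on $U$. Choose a basis of $U$ in which $G$ is upper unitriangular modulo $\eps$. Let $a(g)$ be the upper right entry modulo $\eps$, and let $\eps b(g)$ be the lower left entry. Then $a,b\colon G\to k$ are homomorphisms, and the trace of $(g-1)^2$ is $2\eps a(g)b(g)$. Hence $G=\ker a\cup\ker b$, so $a=0$ or $b=0$. In the first case $U$ is trivial modulo $\eps$, and in the second it has a stable line.
\end{proof}

Choose such a filtration of minimal length. After changing the basis and modifying $\xi$ by a coboundary, we have
\[
G\subset1+I,\qquad I\coloneqq\fu+\eps\fp,
\]
for a partition of $4$ into blocks, which we call the \emph{type}. Thus \eqref{eq:flag} applies. Each block just above the diagonal defines a homomorphism $g\mapsto(\text{that block of }\bar g)$, which is nonzero by minimality. Since $p$ is odd, $G$ is not a union of three proper subgroups. So we may fix $g'=1+y\in G$ such that all these blocks of $\bar y$ are nonzero.

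We have $I^j=\fu^j+\eps\fu^{j-1}$ for $j\geq2$. In particular, $I^5=0$. An iterated commutator of $j$ elements $1+x_i$ of $G$ is congruent modulo $I^{j+1}$ to $1$ plus the corresponding Lie bracket of the $x_i$. By \eqref{eq:constant}, commutators of length four in $G$ are trivial, the derived group $(G,G)$ is abelian, and $(c-1)^2=0$ for $c\in(G,G)$. Applying the last fact to $c$, $c'$ and $cc'$ gives $(c-1)(c'-1)=0$ for $c,c'\in(G,G)$. By multilinearity, for all $x_i$ in the $k$-span of $\{g-1:g\in G\}$,
\begin{equation}\label{eq:identities}
[x_1,[x_2,[x_3,x_4]]]=0,\qquad[x_1,x_2][x_3,x_4]=0.
\end{equation}

\subsection{The local terms}
For a strictly upper triangular $u$ and any $P$, the entries of $[u,P]$ below the diagonal are
\begin{equation}\label{eq:entries}
\begin{aligned}
{[u,P]}_{21}&=u_{23}P_{31}+u_{24}P_{41},&[u,P]_{31}&=u_{34}P_{41},\\
[u,P]_{32}&=u_{34}P_{42}-u_{12}P_{31},&[u,P]_{42}&=-u_{12}P_{41},\\
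[u,P]_{43}&=-u_{13}P_{41}-u_{23}P_{42},\qquad&[u,P]_{41}&=0.
\end{aligned}
\end{equation}
Fix a place $v$, write $P=P_v$, and let $\fs\coloneqq\{u\in\fu:[u,P]\in\fp\}$. This is a subalgebra of $\fu$, and $\rho(G_{F_v})\subset1+\fs$. If $\tr(P\fu^2)=0$, then $\fs=\fu$. Otherwise \eqref{eq:entries} shows that $\fs$ is defined in $\fu$ by the following equations.
\begin{enumerate}[label=(\alph*)]
\item Type $(1,2,1)$ and $P_{41}\neq0$: \ $u=u_{14}E_{14}$.
\item Type $(2,1,1)$ and $(P_{41},P_{42})\neq0$: \ $u_{34}=0$ and $u_{13}P_{41}+u_{23}P_{42}=0$.
\item Type $(1,1,1,1)$ and $P_{41}\neq0$: \ $u_{12}=u_{34}=0$, $u_{13}P_{41}=-u_{23}P_{42}$ and $u_{24}P_{41}=-u_{23}P_{31}$.
\item Type $(1,1,1,1)$, $P_{41}=0$ and $(P_{31},P_{42})\neq0$: \ $u_{23}=0$ and $u_{12}P_{31}=u_{34}P_{42}$.
\end{enumerate}
Here and below we omit the type $(1,1,2)$. It is obtained from $(2,1,1)$ by reflecting all matrices in the antidiagonal and changing the sign of $P$.

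Let $D$ be the diagonal matrix equal to $-i$ on the $i$th block. For $g\in G_v$ with $\bar g=1+u$, set
\[
\gamma_v(g)\coloneqq\tr\bigl(P_v([D,u]-u)\bigr).
\]
We regard functions on $G_v$ as functions on $G_{F_v}$.

\begin{lemma}\label{lem:gamma}
Each $\gamma_v$ is a character, and $\langle\xi,\rho\rangle=-\sum_v\inv_v\beta(\gamma_v)$.
\end{lemma}

\begin{proof}
Let $\widetilde P$ be the entrywise Teichm\"uller lift of $P$, and define $\widetilde\fs$ over $W_2(k)$ in the same way as $\fs$. It is given by the same list of equations. In every case, $\widetilde\fs\to\fs$ is surjective and $\tr(\widetilde Puu')=0$ for $u,u'\in\widetilde\fs$. So $1+u\mapsto\tr(\widetilde Pu)$ is a homomorphism $1+\widetilde\fs\to W_2(k)$, and $f_v\coloneqq\tr(P(\rho_v-1))$ is a character. Compute $\omega_v$ from a set-theoretic lift with values in $1+\widetilde\fs$, and apply this homomorphism. We obtain $\lambda_v(\rho)=\inv_v\beta(f_v)$.

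The function $\ell(g)=\tr(D\dot g)$ is a character of $G$. On $G_v$ it equals $\tr(D[u,P])=\tr(P[D,u])$, so $\ell_v=f_v+\gamma_v$. The lemma follows from Brauer reciprocity for $\beta(\ell)$.
\end{proof}

In type $(1,1,1,1)$ we have characters $a_i(g)=\bar g_{i,i+1}$ and $d_i(g)=\dot g_{ii}$ of $G$, with $\sum d_i=0$. We set $\varphi\coloneqq d_1+d_2$.

\begin{lemma}\label{lem:vanish}
Suppose that $\gamma_v(g)\neq0$ for some $g\in G_v$. Then the type is $(1,1,1,1)$, $a_2(g)=0$, and $a_1(g)a_3(g)\varphi(g)\neq0$.
\end{lemma}

\begin{proof}
Write $g=1+x$, $u=\bar x$, $\gamma=\gamma_v(g)$ and $d_i=d_i(g)$. Since $[D,u]-u\in\fu^2$, we are in one of the cases (a)--(d). Conjugation by $1+\eps P$ sends $x$ to $u$ and $y$ to $\bar y+\eps w$, where $w=\dot y-[\bar y,P]$. Below the diagonal blocks, $w$ agrees with $-[\bar y,P]$, which is given by \eqref{eq:entries}. If $u$ is central in $\fu$, then $(g,g')=1$ by \eqref{eq:constant}, and hence $[u,w]=0$.

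(a) Here $u$ is central and $\gamma=u_{14}P_{41}$. For $i=2,3$ we get $0=[u,w]_{i4}=\bar y_{i4}\gamma$. So $\gamma=0$, a contradiction.

(b) Here $\gamma=u_{14}P_{41}+u_{24}P_{42}$ and $I^4=0$. By \eqref{eq:constant}, $x^2=0$ and $(g,(g,g'))=1$. Hence $-2xyx=[x,[x,y]]=0$, and so $uwu=0$. Since $uwue_4=-\bar y_{34}\gamma\,ue_3$, we have $ue_3=0$. Then $u$ is central, and $0=[u,w]_{34}=\bar y_{34}\gamma$, a contradiction.

(c) Here $x^2=0$ and
\[
\gamma=u_{13}P_{31}+u_{24}P_{42}+2u_{14}P_{41}=d_1-d_4.
\]
By \eqref{eq:identities},
\[
0=[x,[y,[x,y]]]=2(xyxy-yxyx)=2\eps\,\bar y_{12}u_{23}\bar y_{34}(d_1-d_4)E_{14}.
\]
So $u_{23}=0$, and $u=u_{14}E_{14}$ is central. Then $0=[u,w]_{34}=\bar y_{34}\gamma/2$, a contradiction.

(d) Here $a_2(g)=0$ and $\gamma=u_{13}P_{31}+u_{24}P_{42}=\varphi(g)$. It remains to show that $u_{12}u_{34}\neq0$.

Suppose that $u_{12}\neq0$ and $u_{34}=0$. Then $P_{31}=0$, so $d_3=0$ and $d_4=-\gamma$. But \eqref{eq:identities} gives
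\[
0=[x,y]^2=\eps\,u_{12}\bar y_{23}\bar y_{34}(d_3-d_4)E_{14},
\]
a contradiction. The case $u_{12}=0$, $u_{34}\neq0$ follows by reflection.

Suppose that $u_{12}=u_{34}=0$. Then $d_1=-d_3$ and $d_2=-d_4$. Also $u\in\fu^2$, so $(g',(g',g))=1$ and $[y,[y,x]]\in I^4$. Since $x\equiv\eps\diag(d_i)$ modulo $I^2$, the entries $(1,3)$ and $(2,4)$ of this bracket give
\[
d_1-2d_2+d_3=d_2-2d_3+d_4=0.
\]
So all the $d_i$ vanish, and $\gamma=0$, a contradiction.
\end{proof}

\subsection{The exceptional case}
\begin{lemma}\label{lem:exceptional}
Suppose that some $\gamma_v$ is nonzero. Then $p=3$. Moreover, after a conjugation that keeps $G$ inside $1+I$, we have
\[
a_1=a_3=d_1=-d_4,\qquad d_2=d_3=0.
\]
\end{lemma}

\begin{proof}
Conjugation by $1-\eps\sum_it_iE_{i+1,i}$ preserves $1+I$. It adds $t_ia_i$ to $d_i$ and subtracts it from $d_{i+1}$. Let $g$ be as in Lemma~\ref{lem:vanish}. Choose $t_1,t_3$ so that $d_2(g)=d_3(g)=0$, and then rescale the basis so that $a_1(g)=a_3(g)=\varphi(g)$.

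We work in the graded algebra $\bigoplus_jI^j/I^{j+1}$. Let $\Lambda\subset I/I^2$ be the $k$-span of the image of $G-1$, and view the $a_i$ and $d_i$ as linear forms on $\Lambda$. Then $\Lambda$ contains $x=E_{12}+E_{34}+\eps(E_{11}-E_{44})$. For $z\in\Lambda$,
\[
[x,z]=a_2(z)(E_{13}-E_{24})+\eps(\alpha(z)E_{12}+\alpha'(z)E_{34}),
\]
where $\alpha=a_1-d_1+d_2$ and $\alpha'=a_3-d_3+d_4$. The identity $[x,z][x,z']=0$ reads $\alpha(z)a_2(z')=a_2(z)\alpha'(z')$. So $\alpha=\alpha'$ is a multiple of $a_2$. A suitable choice of $t_2$ makes $\alpha=\alpha'=0$ and does not change $x$. Then $c=E_{13}-E_{24}$ lies in $[\Lambda,\Lambda]$.

Write $a_1=s-r$ and $a_3=s+r$. From $\alpha=\alpha'=0$ and $\sum d_i=0$ we get
\[
d_1-d_4=\varphi+s,\qquad d_2-d_4=\varphi+r,\qquad d_1-d_3=\varphi-r.
\]
Therefore
\[
[z,c]=-2s(z)E_{14}+\eps(\varphi-r)(z)E_{13}-\eps(\varphi+r)(z)E_{24}.
\]
The identity $[z',[z,c]]=0$ now reads
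\[
s(z)s(z')+s(z)\varphi(z')+\varphi(z)s(z')=r(z)r(z').
\]
We have $s(x)=\varphi(x)=1$ and $r(x)=0$. Taking $z=z'=x$ gives $p=3$. Taking $z'=x$ then gives $\varphi=s$, and taking $z=z'$ gives $r=0$. The lemma follows.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:four}}
\begin{proof}[Proof of Theorem~\ref{thm:four}]
By Lemma~\ref{lem:gamma}, we may assume that $p=3$ and that $G$ is normalized as in Lemma~\ref{lem:exceptional}. Set $a=a_1$. Each $g\in G$ has diagonal $(1+\eps a(g),1,1,1-\eps a(g))$, so
\[
b(g)\coloneqq\dot g_{12}+\dot g_{34}
\]
is a character of $G$. Powers of functions are taken pointwise in what follows. We claim that, for every $v$,
\begin{equation}\label{eq:cubic}
\beta(\gamma_v^3)=\beta(a_v^3)-a_v\cup b_v\quad\text{in }H^2(F_v,k).
\end{equation}
This is clear if $a_v=0$, since then $\gamma_v=0$ by Lemma~\ref{lem:vanish}.

Assume that $a_v\neq0$. Drop the subscript $v$, and write $u=\rho_v-1$. By \eqref{eq:entries}, $P_{41}=0$ and $P_{31}=P_{42}$. Computing the entries of $\dot g=[u,P]$, we find
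\begin{equation}\label{eq:ab}
a=\varphi=P_{32}a_2+\gamma,\qquad b\in P_{32}(u_{13}-u_{24})+ka.
\end{equation}
Since $\rho_v$ is a homomorphism, we also have the identity of cochains
\begin{equation}\label{eq:u14}
a\cup u_{24}+u_{13}\cup a=-\delta u_{14}.
\end{equation}

Suppose that $a_2=0$ on $G_v$. Then $\gamma=a$, and $u_{13},u_{24}$ are characters. By \eqref{eq:ab}, \eqref{eq:u14} and anticommutativity, $a\cup b=0$ in cohomology. This is \eqref{eq:cubic}.

Suppose that $a_2\neq0$ on $G_v$. Then \eqref{eq:entries} gives $P_{31}=P_{42}=0$, so $\gamma=0$ and $a=P_{32}a_2$. The cochains $P_{32}u_{13}$, $P_{32}u_{24}$ and $a^2/2$ all have coboundary $-a\cup a$. Hence
\[
\eta_1=P_{32}u_{13}-a^2/2,\qquad\eta_2=P_{32}u_{24}-a^2/2
\]
are characters, and $b\in\eta_1-\eta_2+ka$. Multiplying \eqref{eq:u14} by $P_{32}$, we obtain
\[
[a\cup b]=\tfrac12[a\cup a^2+a^2\cup a]=-[a\cup a^2+a^2\cup a].
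\]
If $\widetilde a$ is a set-theoretic lift of $a$ to $W_2(k)$, then $\delta(\widetilde a^{\,3})=-3(a\cup a^2+a^2\cup a)$. So $[a\cup b]=\beta(a^3)$, which proves \eqref{eq:cubic}.

The maps $\beta$ and $\inv_v$ commute with the Frobenius of $k$. By \eqref{eq:cubic} and Brauer reciprocity for the global class $\beta(a^3)-a\cup b$,
\[
\Bigl(\sum_v\inv_v\beta(\gamma_v)\Bigr)^3=\sum_v\inv_v\beta(\gamma_v^3)=0.
\]
Lemma~\ref{lem:gamma} gives $\langle\xi,\rho\rangle=0$. As $\xi$ was arbitrary, $\rho$ lifts by Proposition~\ref{prop:pt}.
\end{proof}

\section{Proof of Theorem~\ref{thm:large}}

\subsection{Lifting points in large characteristic}
The following consequence of generic smoothness is an elementary form of the Ax--Kochen principle.

\begin{lemma}\label{lem:generic}
Let $Y\to X$ be a morphism of schemes of finite type over $\Z$. There is an integer $N$ with the following property. If $k$ is a finite field of characteristic greater than $N$, then every $x\in X(k)$ has a lift $\widetilde x\in X(W_2(k))$ such that every point of $Y(k)$ above $x$ lifts to a point of $Y(W_2(k))$ above $\widetilde x$.
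\end{lemma}

\begin{proof}
By Noetherian induction, we may assume that $X$ is integral and replace it by a nonempty open subscheme. If its function field has positive characteristic, the statement is vacuous for large $N$. Otherwise, partition the generic fiber of $Y$ into finitely many smooth locally closed subschemes, and spread them out. After shrinking $X$, the scheme $X$ is smooth over $\Z$, and $Y$ is set-theoretically a union of locally closed subschemes that are smooth over $X$. The lifts exist by smoothness.
\end{proof}

We apply this to the following schemes. For a commutative ring $R$, let $X(R)$ be the set of $R$-module direct summands $A\subset M_n(R[\eps])$ with
\[
A\cdot A\subset A,\qquad A^{2n}=0,\qquad\tr(A)=0.
\]
Let $Y(R)$ be the set of triples $(A,A',P)$, where $A,A'\in X(R)$, $A'\subset A$, and $P\in M_n(R)$ satisfies $\dot x=[\bar x,P]$ for all $x\in A'$. These functors are represented by closed subschemes of finite unions of products of Grassmannians and affine spaces. We set $p_0(n)\coloneqq\max(N,2n)$, where $N$ is given by Lemma~\ref{lem:generic} for the map $(A,A',P)\mapsto A$.

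\subsection{A central extension}
Assume that $p>2n$. Let $R$ be $k$ or $W_2(k)$, and let $A\in X(R)$. By analogy with the central extension of a loop algebra, define
\[
\fe(A)\coloneqq A\oplus R,\qquad[(x,s),(y,t)]\coloneqq([x,y],\tr(\dot x\bar y)).
\]
The bracket is alternating, because $2\tr(\dot x\bar x)$ is the coefficient of $\eps$ in $\tr(x^2)=0$. It satisfies the Jacobi identity, because the second coordinate of the Jacobi sum is twice the coefficient of $\eps$ in $\tr([x,y]z)=0$.

The Lie algebra $\fe(A)$ is nilpotent of class at most $2n<p$. The Baker--Campbell--Hausdorff formula therefore makes it a group $\mathcal E(A)$, functorially in Lie homomorphisms \cite{Laz54}. The map $(x,s)\mapsto\exp x$ exhibits $\mathcal E(A)$ as a central extension of $1+A$ by $R$.

Let $R=k$ and $g=\exp x$. Then $\bar x^n=0$, and the derivative of the exponential gives $\bar g^{-1}\dot g=\sum_{j=1}^{2n-1}(-\ad\bar x)^{j-1}(\dot x)/j!$. So the adjoint action $\exp\ad(x,s)$ of $(x,s)\in\mathcal E(A)$ on $\fe(A)$ is
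\begin{equation}\label{eq:adjoint}
(y,t)\longmapsto\bigl(gyg^{-1},\ t+\tr(\dot g\bar g^{-1}\cdot\bar g\bar y\bar g^{-1})\bigr).
\end{equation}

Finally, let $(A,A',P)\in Y(R)$, and set $r_P(x,s)\coloneqq s+\tr(P\bar x)$. For $x,y\in A'$ we have $\tr(\dot x\bar y)=-\tr(P[\bar x,\bar y])$. So $r_P$ vanishes on brackets in $\fe(A')$, and it defines a group homomorphism $\mathcal E(A')\to R$ that is the identity on the central subgroup $R$.

\subsection{Proof of Theorem~\ref{thm:large}}
\begin{proof}[Proof of Theorem~\ref{thm:large}]
We use the assumptions and notation of \S\ref{subsec:def}, so now $\mu_{p^2}\subset F$. Fix a locally trivial $\xi$. Let $A$ and $A_v$ be the $k$-spans of the elements $g-1$ for $g\in G$ and $g\in G_v$, respectively. They are closed under multiplication. Products of $n$ elements of $A$ vanish modulo $\eps$, so $A^{2n}=0$. Each $g-1$ is constant and nilpotent, so $\tr(A)=0$. Thus $(A,A_v,P_v)\in Y(k)$ for every $v$. By Lemma~\ref{lem:generic}, there is a single $\widetilde A\in X(W_2(k))$ such that each of these triples lifts to a triple $(\widetilde A,\widetilde A_v,\widetilde P_v)\in Y(W_2(k))$.

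The homomorphism $r_{P_v}$ splits the central extension $\mathcal E(A_v)\to1+A_v$. So the obstruction in $H^2(F,k)$ to lifting $\rho_\xi$ to $\mathcal E(A)$ vanishes at every place. Since $\mu_p\subset F$, it vanishes. Let $\widehat\rho\colon G_F\to\mathcal E(A)$ be a lift of $\rho_\xi$.

The kernel of $\mathcal E(\widetilde A)\to\mathcal E(A)$ is $p\,\fe(\widetilde A)\simeq\fe(A)$, with the action \eqref{eq:adjoint}. Let $\Omega=(m,-h)\in Z^2(F,\fe(A))$ represent the obstruction to lifting $\widehat\rho$ to $\mathcal E(\widetilde A)$. The homomorphism
\[
\mathcal E(\widetilde A)\longrightarrow\GL_n(W_2(k)),\qquad(x,s)\longmapsto\exp\bar x,
\]
shows that $\omega\coloneqq\bar m$ represents $o(\rho)$. For $g=\rho_\xi(\sigma)$ we have $\dot g\bar g^{-1}=\xi(\sigma)$. So by \eqref{eq:adjoint}, the second coordinate of the equation $\delta\Omega=0$ reads $\delta h=\tr(\xi\cup\omega)$. As in \cite[Lemma~5.1]{Sca26}, formula \eqref{eq:pairing} becomes
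\[
\langle\xi,\rho\rangle=\sum_v\inv_v[r_{P_v}\circ\Omega_v].
\]

Since $\xi_v=\delta P_v$, formula \eqref{eq:adjoint} shows that the linear form $r_{P_v}\colon\fe(A)\to k$ is $G_{F_v}$-invariant. We may therefore replace $\Omega_v$ by a cohomologous cocycle. We compute it from a set-theoretic lift of $\widehat\rho_v\colon G_{F_v}\to\mathcal E(A_v)$ to $\mathcal E(\widetilde A_v)$. Applying the homomorphism $r_{\widetilde P_v}\colon\mathcal E(\widetilde A_v)\to W_2(k)$, we obtain
\[
[r_{P_v}\circ\Omega_v]=\beta(r_{P_v}\circ\widehat\rho_v).
\]
This class is zero, because $\mu_{p^2}\subset F_v$. Hence $\langle\xi,\rho\rangle=0$ for every locally trivial $\xi$, and $\rho$ lifts by Proposition~\ref{prop:pt}.
\end{proof}

\end{document}
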